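# Exact column generation in strongly quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear program with $m$ rows whose columns are the images, under an arbitrary real matrix, of the vertices of a rational polytope given by a pricing oracle. We solve it exactly, by adaptive column randomization, in $S^{O(1+\log m/\log\log S)}$ expected operations. Here $S$ measures the dimensions and the encoding length of one vertex. The bound does not depend on the matrix, the costs or the right-hand side. It is polynomial for polylogarithmic $m$ and is always $S^{o(\log S)}$. Earlier data-independent bounds were polynomial only for constant $m$, and were exponential in general.

## 1. Introduction

Akchen and Mišić [1] propose solving a linear program with very many columns by sampling $K$ of them. They bound the optimality gap by a bias term plus a term of order $1/\sqrt K$. The constant in the second term involves the largest dual basic solution, so it can be arbitrarily large even in fixed dimension. We address the question behind their work: how much effort does it take to solve such a program exactly, and must that effort depend on the numerical data?

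### The model

We use the standard setting of column generation. Let $P\subset\mathbb R^N$ be a nonempty polytope with vertex set $\mathcal V$. Each vertex is rational, with encoding length at most a known number $\varphi$. A *pricing oracle* takes $w\in\mathbb Z^N$ and returns a vertex minimizing $w^\top v$. For arbitrary real $M\in\mathbb R^{m\times N}$, $b\in\mathbb R^m$ and $c\in\mathbb R^N$, consider

$$
\min\Big\{\sum_{v\in\mathcal V}(c^\top v)\,x_v \;:\; \sum_{v\in\mathcal V}(Mv)\,x_v=b,\ x\ge0\Big\}.\tag{LP}
$$

An *operation* is an oracle call, an arithmetic operation or comparison on reals, a bit operation, or a coin toss. With logarithms to base 2, put

$$
S=\max\{16,\ N+m+\varphi\},\qquad Q=S^{\,1+\log(m+1)/\log\log S}.
$$

For 0/1 polytopes, $S=O(N+m)$.

### Previous results

- **Sampling from a fixed distribution** gives approximate guarantees [1, 2, 7]. Clarkson's adaptive sampling [3] is exact, but scans all columns.
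- **The ellipsoid method** [10] takes time polynomial in $S$ and the encoding length of the data. Frank and Tardos [9] remove the dependence on $c$, but not on $M$. Dadush, Végh and Zambelli [6] replace encoding length by a condition number of the system.
- **Parametric search** gives bounds independent of the data when the pricing algorithm can be simulated parametrically (Megiddo [13]; Norton, Plotkin and Tardos [14]; Cohen and Megiddo [5]). The exponent grows at least linearly with $m$.
- **Explicit linear programs** are now solvable in strongly polynomial time (OpenAI [15]; improved by Li, Tang and Fang [11]). Applied to (LP), this takes time polynomial in $|\mathcal V|$, which is generally exponential.

To our knowledge, no subexponential bound independent of $M$ was known for (LP).

### New results

**Theorem 1.** There is a Las Vegas algorithm that returns optimal primal and dual solutions of (LP), or a certificate of infeasibility or unboundedness, in $Q^{O(1)}$ expected operations. If $M,b,c$ are rational with total encoding length $L$, every number computed has encoding length $(QL)^{O(1)}$.

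In particular, in the sense of Frank and Tardos:

- For every fixed $k$, the algorithm is **strongly polynomial when $m\le(\log S)^k$**.
- For every $m$, it is **strongly quasi-polynomial**, using $S^{O(\log S/\log\log S)}$ operations.

**Corollary 2.** Let $\Pi\subseteq\mathbb R^N$ be a polyhedron defined by rational inequalities of encoding length at most $\varphi$ and given by a separation oracle. For arbitrary real $A\in\mathbb R^{m\times N}$, $b$ and $c$, the problem $\min\{c^\top z: z\in\Pi,\ Az\le b\}$ can be solved within the same bounds.

This extends the Frank–Tardos theorem from real objectives to real constraints. It applies to matching, matroid intersection and subtour polytopes with arbitrary side constraints. It cannot be obtained by applying [15] to a compact formulation of $\Pi$, since the matching polytope has none [16].

We do not obtain a polynomial bound for all $m$, or a deterministic algorithm. Both remain open. The constants in the exponent are not optimized.

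### Method

A sampled program gives a dual solution that violates an inverse-polynomial fraction of the constraints. We sample again inside intersections of violated sets, and combine the resulting dual solutions by Helly's theorem. This raises the violated fraction to a power, so the number of correct digits grows geometrically (Section 3).

We apply this amplification twice. The first application makes the violated *volume* exponentially small on any given list of faces of $P$ (Section 4). A violation of such small volume is confined to a proper face. The second application amplifies the *codimension* of that face until the face is empty (Section 5).

Sampling among violated constraints is due to Clarkson [3]. Iterating Radon points appears in Clarkson et al. [4]. Identifying a tight inequality from a large dual multiplier goes back to Tardos [17]. The new ingredients are an amplifier that never lists the columns, and its application to the face lattice.

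## 2. Tools

We use four known results.

**(T1) Explicit linear programming [15, 11].** An explicit real linear program can be solved, with a dual solution or a certificate, in a number of operations polynomial in its dimensions. On rational input, all intermediate numbers have polynomial length.

**(T2) Oracle polyhedra [10, Sections 6.2–6.5].** For rational polyhedra with a known encoding bound, optimization and separation are polynomially equivalent. Either oracle for a polytope allows us to compute in polynomial time:

- its affine hull;
- the lexicographically first optimal vertex for a rational objective;
- a representation of a given rational point as a convex combination of vertices;
- if the polytope is full-dimensional in $\mathbb R^d$, an optimal dual solution supported on at most $d$ facets.

These statements apply to faces of $P$ and to their intersections with rational halfspaces.

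**(T3) Sign-preserving rounding [9].** Given $w\in\mathbb R^N$ and an integer $B$, one can compute in $\operatorname{poly}(N,\log B)$ operations an integer vector $\tilde w$ of length $\operatorname{poly}(N,\log B)$ such that $\tilde w^\top a$ and $w^\top a$ have the same sign for all $a\in\mathbb Z^N$ with $\|a\|_1\le B$. On rational input, intermediate numbers have polynomial length. See [12, Section 2.4] for real input.

**(T4) Volume and sampling [8].** For a full-dimensional polytope as in (T2), one can estimate the volume within a factor $1\pm\gamma$, with failure probability $\delta$. One can also draw a rational point of the polytope whose probability of lying in any given halfspace is within $\gamma$ of the uniform probability. The time is polynomial in the dimension, the encoding bound, $1/\gamma$ and $\log(1/\delta)$.

For $y\in\mathbb R^m$, define the reduced cost and the violated set by

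$$
f_y(z)=(c-M^\top y)^\top z,\qquad V(y)=\{z\in P:f_y(z)<0\}.
$$

Thus $y$ is dual feasible for (LP) exactly when $V(y)=\emptyset$.

**Lemma 3.** Let $k\ge2$, $t=(m+1)(k-1)+1$ and $y^1,\dots,y^t\in\mathbb R^m$. The polytope

$$
\bigcap_{I\subseteq[t],\ |I|=k-1}\operatorname{conv}\{y^i:i\notin I\}
$$

is nonempty. Let $\bar y=\operatorname{Deep}_k(y^1,\dots,y^t)$ be its lexicographically first point. Then:

1. Every point of $V(\bar y)$ lies in at least $k$ of the sets $V(y^i)$.
2. The point $\bar y$ can be computed in $t^{O(k)}$ operations.
3. If each $y^i$ has encoding length at most $\ell$, then $\bar y$ has length $(m+1)^{O(1)}\ell$.

*Proof.* Any $m+1$ of the hulls together omit at most $t-1$ indices, so they share a point $y^i$. Helly's theorem gives nonemptiness.

Suppose $z\in P$ lies in at most $k-1$ sets $V(y^i)$, and choose $I$ containing those indices. The affine function $y\mapsto f_y(z)$ is nonnegative on the corresponding hull, hence at $\bar y$. This proves (1).

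For (2), introduce convex multipliers for each hull and apply (T1) $m$ times. For (3), note that $\bar y$ is a vertex of the intersection. Passing between vertices and inequalities in $\mathbb R^m$ multiplies the length of an individual vertex or inequality by $O(m^2)$ [10, Section 6.2]. ∎

## 3. Amplification

Fix

$$
r=\lceil\sqrt{\log S}\,\rceil\ge2,\qquad T=(m+1)(r-1)+1,\qquad \Gamma=(2m+3)T,\qquad \varepsilon_j=\Gamma^{-2}2^{-r^j}.
$$

Note that $1/\varepsilon_0=S^{O(1)}$.

A **task system** with tolerance $\tau\in(0,\varepsilon_0)$ is a family of objects called *tasks*. Each task $C$ has a monotone, finitely subadditive function $\mu_C$ from the Borel subsets of $P$ to $[0,1]$. Write

$$
\operatorname{err}(C,y)=\mu_C(V(y)).
$$

The system provides three routines.

- **Condition$(C,y)$** returns a task $C|y$ such that, for every Borel set $X$,
$$
\mu_C(V(y)\cap X)\le(\operatorname{err}(C,y)+\tau)\,\mu_{C|y}(X).\tag{1}
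$$
- **Test$(C,y,\varepsilon)$**, for $\varepsilon\ge\tau$, flags $C$ if $\operatorname{err}(C,y)>2\varepsilon$. It does not flag $C$ if $\operatorname{err}(C,y)\le\varepsilon$.
- **Base$(\mathcal L)$** returns $y$ with $\operatorname{err}(C,y)\le\varepsilon_0$ for every task $C$ in the list $\mathcal L$. Its outputs lie in a finite set $Y$ that does not depend on $\mathcal L$.

Test and Base use fresh randomness and may fail with a probability that the caller prescribes.

The guiding example takes $\mu_C$ to be a sampling distribution, and $C|y$ to be that distribution conditioned on negative reduced cost. Base is then ordinary column randomization.

**Theorem 4.** Suppose $\log(1/\tau)=S^{O(1)}$, and let $\beta\ge\max\{1,\ln|Y|\}$ be known. Given a list $\mathcal L$ of tasks and $\delta\in(0,1)$, one can find, with probability at least $1-\delta$, a point $y$ such that

$$
\operatorname{err}(C,y)\le\tau\qquad\text{for all }C\in\mathcal L.
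$$

Moreover:

1. The output is a convex combination of outputs of Base. It lies in a finite set $Y'$, independent of $\mathcal L$ and $\delta$, with $\ln|Y'|\le Q^{O(1)}\beta$.
2. The number of routine calls, the list lengths, the inverse failure probabilities requested, and all other work are polynomial in $Q$, $\beta$, $|\mathcal L|$ and $1/\delta$.
3. Every task used arises from $\mathcal L$ by $O(\log^2S)$ conditionings.

*Proof.* Let $h$ be the least index with $\varepsilon_h\le\tau$. Then $r^h=S^{O(1)}$, so $h=O(\log S/\log\log S)$. Put

$$
D=((m+2)T)^h,\qquad J=T^r.
$$

Since $T\le(m+1)r$, both $D$ and $J$ are $Q^{O(1)}$. Also put

$$
u=|\mathcal L|+\big\lceil 2J\big(D\beta+\ln(4D/\delta)\big)\big\rceil,\qquad s=2(m+2)u.
$$

We define two families of procedures.

| Procedure | Maximum list length | Error achieved on every entry |
|---|---|---|
| $\mathrm{Short}_j$, $0\le j\le h$ | $s$ | $\varepsilon_j$ |
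| $\mathrm{Long}_j$, $0\le j<h$ | $sJ$ | $2(m+1)\varepsilon_j$ |

The procedure $\mathrm{Short}_0$ is Base. The final output is $\mathrm{Short}_h(\mathcal L)$.

**Procedure $\mathrm{Long}_j(\mathcal M)$.** Start with an empty list $\mathcal F$. For $i=1,\dots,m+2$:

1. Draw $s/2$ entries of $\mathcal M$ independently and uniformly.
2. Run $\mathrm{Short}_j$ on these entries together with $\mathcal F$, obtaining $y^i$.
3. Run Test$(C,y^i,\varepsilon_j)$ on every entry $C$ of $\mathcal M$. Abort if more than $u$ entries are flagged. Otherwise add the flagged entries to $\mathcal F$.

Return $\operatorname{Deep}_2(y^1,\dots,y^{m+2})$.

**Procedure $\mathrm{Short}_{j+1}(\mathcal M)$.** For $t=1,\dots,T$, obtain $y^t$ by running $\mathrm{Long}_j$ on all tasks

$$
C|y^{t_1}|\cdots|y^{t_k},\qquad C\in\mathcal M,\quad 0\le k<r,\quad t_1<\dots<t_k<t.
$$

Return $\operatorname{Deep}_r(y^1,\dots,y^T)$.

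The list limits are respected: $s/2+(m+1)u\le s$, and $[T]$ has at most $J$ subsets of size less than $r$.

*Failure probability.* The map Deep is deterministic. Hence all possible outputs of $\mathrm{Short}_j$ lie in a fixed set $Y_j$ with

$$
|Y_j|\le|Y|^{((m+2)T)^j}\le e^{D\beta}.
$$

Call a sample drawn by $\mathrm{Long}_j$ *misleading* if some $y\in Y_j$ has error greater than $\varepsilon_j$ on more than $u$ entries of $\mathcal M$, but on no sampled entry. Conditionally on the past, this has probability at most

$$
e^{D\beta}\Big(1-\frac{u}{sJ}\Big)^{s/2}\le e^{D\beta-u/(2J)}\le\frac{\delta}{4D}.
$$

The whole run draws at most $2D$ samples and makes at most $3DsJ$ calls to Base and Test. Give each such call failure probability $\delta/(6DsJ)$. With probability at least $1-\delta$, no sample is misleading and no routine fails. Assume this event. We verify the table by induction.

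*Correctness of $\mathrm{Long}_j$.* Each $y^i$ has error at most $\varepsilon_j$ on its sample. So at most $u$ entries have larger error, and the procedure does not abort.

Once an entry is flagged, all later $y^i$ have error at most $\varepsilon_j$ on it. Thus each entry $C$ is flagged at most once. There is therefore an index $i_0$ such that $\operatorname{err}(C,y^i)\le2\varepsilon_j$ for all $i\ne i_0$. By Lemma 3, the output $\bar y$ satisfies $V(\bar y)\subseteq\bigcup_{i\ne i_0}V(y^i)$. Subadditivity gives $\operatorname{err}(C,\bar y)\le2(m+1)\varepsilon_j$.

*Correctness of $\mathrm{Short}_{j+1}$.* Fix $C\in\mathcal M$ and $t_1<\dots<t_r$. Applying (1) repeatedly, and using $\tau<\varepsilon_j$, gives

$$
\mu_C\Big(\bigcap_{k=1}^rV(y^{t_k})\Big)
\le\prod_{k=1}^r\Big(\operatorname{err}\big(C|y^{t_1}|\cdots|y^{t_{k-1}},\,y^{t_k}\big)+\tau\Big)
\le\big((2m+3)\varepsilon_j\big)^r.
$$

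By Lemma 3, at most $T^r$ such intersections cover the violated set of the output. Its error is therefore at most

$$
(\Gamma\varepsilon_j)^r=\Gamma^{-r}2^{-r^{j+1}}\le\varepsilon_{j+1}.
$$

This proves the main assertion. Claim 1 holds with $Y'=Y_h$. Claim 2 follows from the bounds on $D,J,s$ and Lemma 3. A task is conditioned at most $hr$ times, which proves claim 3. ∎

The procedures Long ensure that the factor $J$ is paid once, rather than once per level. This is what saves the factor $\log\log S$ in the exponent.

## 4. Making the violated volume small

### Restricted masters

In Sections 4 and 5, we augment (LP) by a fixed set $E$ of at most $2m$ explicit columns, with costs, whose cone contains $b$. Section 6 supplies $E$.

A *restricted master* is the program on $E$ and a subset of $\mathcal V$. It is always feasible. If any restricted master is unbounded, so is the augmented program, and the entire algorithm stops with a certificate. We count this as success in all probability statements below.

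Otherwise, solve the restricted master by (T1). By at most $m$ line moves that keep tight constraints tight, move its dual optimum to a minimal face of the dual polyhedron. Complementary slackness shows that this face is optimal. It is an affine subspace defined by at most $m$ columns. Return its point of least norm.

All points obtainable in this way lie in a fixed set $Y$ with

$$
\ln|Y|\le m\ln(|\mathcal V|+2m+1)\le\beta=S^{O(1)}.
$$

### Faces

Give each nonempty face $F$ of $P$ a *frame* $v_0,\dots,v_d$ of affinely independent vertices, where $d=\dim F$, as follows. Start with the lexicographically first vertex. Given $v_0,\dots,v_i$, compute by a fixed rule a basis of the directions orthogonal to their affine hull. Minimize each basis vector and its negative over $F$, breaking ties lexicographically. Append the first minimizer outside that affine hull, and stop if there is none.

The frame depends only on $F$ and is computable by (T2). We store faces by their frames. In frame coordinates, $F$ is full-dimensional and its vertices have encoding length $S^{O(1)}$.

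Let $g_F$ be the average of the frame. It lies in the relative interior of $F$. Let $\lambda_F$ be the uniform probability measure on $F$, which is a point mass if $d=0$.

**Lemma 5.** Given $F$, $y$ and $\gamma\in(0,1)$, one can compute a rational affine function $\tilde f$ such that $\{z\in F:\tilde f(z)\le0\}$ and $F\cap V(y)$ differ by a set of $\lambda_F$-measure at most $\gamma$. The work and the length of $\tilde f$ are polynomial in $S$ and $\log(1/\gamma)$.

*Proof.* If $f=f_y$ is constant on $F$, take $\tilde f=1$ or $\tilde f=-1$. Otherwise rescale $f$ so that $\max_i|f(v_i)|=1$. Frame coordinates on $F$ are bounded by $2^{S^{O(1)}}$. Approximating the values $f(v_i)$ by binary search therefore gives $|\tilde f-f|\le\gamma'=\gamma/(4N)$ on $F$.

The two sets differ only where $|f|\le\gamma'$. If such a point exists, the range of $f$ on $F$ has length $\omega\ge1/2$. The face contains the two pyramids over any level set of $f$, with apexes at a minimizer and a maximizer. Hence the density of $f$ under $\lambda_F$ is at most $d/\omega\le2N$. It follows that $\lambda_F(|f|\le\gamma')\le4N\gamma'=\gamma$. ∎

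**Proposition 6.** Let $\tau\in(0,\varepsilon_0)$ satisfy $\log(1/\tau)=S^{O(1)}$. Given a list $\mathcal L$ of nonempty faces, one can find, with probability at least $1-\delta$, a point $y$ with

$$
\lambda_F(V(y))\le2\tau\qquad\text{for all }F\in\mathcal L.
$$

The work is polynomial in $Q$, $|\mathcal L|$ and $1/\delta$. The output is a convex combination of dual optima of restricted masters solved during the run. It lies in a fixed finite set $Y'$ with $\ln|Y'|=Q^{O(1)}$.

*Proof.* We construct a task system. A task is a tuple $C=(F;y^1,\dots,y^k)$ with $k\ge0$. Define

$$
R=F\cap V(y^1)\cap\dots\cap V(y^k),\qquad
\mu_C(X)=\frac{\lambda_F(R\cap X)}{\lambda_F(R)+\tau^{k+1}}.
$$

*Condition* appends $y$ to the tuple. Inequality (1) holds because

$$
\mu_C(V(y)\cap X)=\frac{\lambda_F(R\cap V(y))+\tau^{k+2}}{\lambda_F(R)+\tau^{k+1}}\ \mu_{C|y}(X).
$$

For the other two routines, Lemma 5 lets us replace $R$, or $R\cap V(y)$, by a rational polytope that differs from it in measure at most $\tau^{k+2}/100$. Since $k=O(\log^2S)$, this needs only $S^{O(1)}$ bits. Polytopes of measure zero are recognized exactly by (T2).

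*Test.* Put $a=\lambda_F(R\cap V(y))$ and $p=\lambda_F(R)$. The rational approximations and (T4) give estimates satisfying

$$
|\hat a-a|\le\frac{a+\tau^{k+2}}{50},\qquad |\hat p-p|\le\frac{p+\tau^{k+1}}{50}.
$$

Let $e=\operatorname{err}(C,y)$ and $\hat e=\hat a/(\hat p+\tau^{k+1})$. Then $|\hat e-e|\le(e+\tau)/10$. For $\varepsilon\ge\tau$, flagging exactly when $\hat e>3\varepsilon/2$ meets the specification.

*Base.* Suppose we are given $\ell$ tasks and a failure probability $\delta'$. For each task whose approximation $\tilde R$ has positive measure, use (T4) with $\gamma=\varepsilon_0/4$ to draw

$$
K=\big\lceil(2/\varepsilon_0)\big(\beta+\ln(\ell/\delta')\big)\big\rceil
$$

independent points of $\tilde R$. Write each point as a convex combination of vertices of $P$. Solve the restricted master on all these vertices and return its dual optimum $y\in Y$. No sampled point lies in $V(y)$.

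Now fix any $y\in Y$ and any listed task with $\operatorname{err}(C,y)>\varepsilon_0$. Then

$$
\lambda_F(\tilde R\cap V(y))>(\varepsilon_0-\tau/100)\big(\lambda_F(R)+\tau^{k+1}\big)\ge\tfrac34\varepsilon_0\,\lambda_F(\tilde R).
$$

So $\tilde R$ has positive measure, and each of its samples lies in $V(y)$ with probability at least $\varepsilon_0/2$. By a union bound, Base fails with probability at most $\ell|Y|e^{-K\varepsilon_0/2}\le\delta'$.

Apply Theorem 4 to the listed faces, viewed as tasks with $k=0$. It gives $\lambda_F(V(y))\le\tau(1+\tau)\le2\tau$. ∎

## 5. From small volume to exact feasibility

Small volume alone does not give feasibility, since a real halfspace can cut off an arbitrarily small piece of $P$. We now use the rationality of $P$ to locate such a piece.

For a facet of a face $F$, its *slack* is the affine function $\sigma$ on $F$ that vanishes on the facet and has maximum 1. If $G\subseteq F$ is a nonempty face, then $\sigma(g_G)$ is a rational number of length $S^{O(1)}$. We may therefore fix an integer $\kappa=2^{S^{O(1)}}$ such that, for all such $F,\sigma,G$,

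$$
\sigma(g_G)=0\quad\text{or}\quad\sigma(g_G)\ge1/\kappa.\tag{2}
$$

Put $\theta=1/(4N\kappa)$. The *core* of a $d$-dimensional face $F$ is the finite set

$$
F^\circ=\{(1-\theta^d)v+\theta^dg_F:\ v\text{ a vertex of }F\}.
$$

Call $F$ *bad for $y$* if $F^\circ$ meets $V(y)$. With $f=f_y$, this means

$$
-\min_Ff>\theta^d\big(f(g_F)-\min_Ff\big).\tag{3}
$$

A vertex is bad exactly when its reduced cost is negative.

**Lemma 7.** Let $F$ be a nonempty face and $y\in\mathbb R^m$.

1. If $F$ is bad, then $\lambda_F(V(y))\ge(\theta^N/\kappa)^N$.
2. If $F$ contains a bad face, then it contains a bad face that contains all the others. In $S^{O(1)}$ operations, one can find this face or determine that there is none.

*Proof.* Both claims are immediate if $f=f_y$ is constant on $F$. Otherwise let $d=\dim F\ge1$, and rescale $f$ so that its range on $F$ has length 1. Linear programming duality gives facet slacks $\sigma_i$ and multipliers $\alpha_i\ge0$ with

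$$
f-\min_Ff=\sum_{i=1}^d\alpha_i\sigma_i\quad\text{on }F.\tag{4}
$$

Evaluating at a maximizer shows that $\sum_i\alpha_i\ge1$.

*Claim 1.* The point $g_F$ lies on no facet of $F$. By (2) and (4), $f(g_F)-\min_Ff\ge1/\kappa$. If $F$ is bad, (3) gives $-\min_Ff>\theta^d/\kappa$. Shrink $F$ toward a minimizer of $f$ by the factor $\theta^d/\kappa$. The resulting set lies in $V(y)$ and has measure $(\theta^d/\kappa)^d\ge(\theta^N/\kappa)^N$.

*Claim 2.* If $F$ is bad, it is the required face. Suppose it is not. Then (3) fails, so $-\min_Ff\le\theta^d$.

Let $G\subsetneq F$ be bad. Then $\min_Gf<0$, and (3) applied to $G$ gives

$$
\theta^{\dim G}\big(f(g_G)-\min_Gf\big)<-\min_Gf\le\theta^d.
$$

Since $\dim G\le d-1$, we get $f(g_G)<\theta$. Consequently $f(g_G)-\min_Ff<2\theta$.

Choose an index $i$ with the largest multiplier in (4), so that $\alpha_i\ge1/N$. Then

$$
\sigma_i(g_G)<2N\theta<1/\kappa.
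$$

By (2), $\sigma_i(g_G)=0$. Since $g_G$ is in the relative interior of $G$, all of $G$ lies in the facet $\{\sigma_i=0\}$. The index $i$ does not depend on $G$, so this facet contains every bad subface of $F$. Replace $F$ by the facet and repeat. After at most $N$ steps we reach the required bad face.

It remains to implement this procedure. All core points of all faces are rational of length $S^{O(1)}$. By (T3), we can replace $c-M^\top y$ by a short integer vector with the same sign at every core point. This leaves the family of bad faces unchanged, and the argument above applies to the new linear function. A bad subface exists exactly when its minimum over $F$ is negative. That test, the test (3) and the representation (4) are all computable by (T2). ∎

**Proposition 8.** In $Q^{O(1)}$ operations one can find, with probability at least $1/2$, a point $y$ with $V(y)=\emptyset$. The output is a convex combination of dual optima of restricted masters solved during the run.

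*Proof.* We construct a second task system, with tolerance $\tau=\varepsilon_0^{N+1}$. Its tasks are the faces of $P$, including the empty face. Define

$$
\mu_F(X)=\max\big\{\varepsilon_0^{\,\dim F-\dim G}:\ G\subseteq F\text{ a nonempty face},\ G^\circ\cap X\ne\emptyset\big\},
$$

where an empty maximum is 0. This function is monotone and subadditive, and takes values in $[0,1]$.

*Condition.* Let $F'=F|y$ be the largest bad subface from Lemma 7, or the empty face if there is none. In the first case $\operatorname{err}(F,y)=\varepsilon_0^{\dim F-\dim F'}$. In the second case the error is 0.

Suppose $G\subseteq F$ and $G^\circ$ meets $V(y)\cap X$. Then $G$ is bad, so $G\subseteq F'$. Hence

$$
\varepsilon_0^{\dim F-\dim G}=\operatorname{err}(F,y)\,\varepsilon_0^{\dim F'-\dim G}\le\operatorname{err}(F,y)\,\mu_{F'}(X).
$$

This proves (1).

*Test.* Lemma 7 computes the error exactly.

*Base.* Apply Proposition 6 to the nonempty listed faces, with tolerance

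$$
\tau_1=\tfrac13\min\{\varepsilon_0,\ (\theta^N/\kappa)^N\}.
$$

By Lemma 7(1), no listed face is itself bad for the output. Each therefore has error at most $\varepsilon_0$. The outputs lie in a fixed set whose log-cardinality is $Q^{O(1)}$.

Apply Theorem 4 to the single task $P$, with $\delta=1/2$. It gives $\operatorname{err}(P,y)\le\varepsilon_0^{N+1}$. A violated vertex would give error at least $\varepsilon_0^N$. So no vertex is violated, and $V(y)=\emptyset$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* First consider the program augmented by $E$. Run Proposition 8, recording the cheapest primal solution $x$ among all restricted masters solved. Check the output $y$ exactly by Lemma 7(2). If the run aborts or $V(y)\ne\emptyset$, start again. Each trial takes $Q^{O(1)}$ operations, and the expected number of trials is at most two.

Suppose no unbounded restricted master is met. The accepted $y$ is a convex combination of restricted dual optima. Each of these satisfies the dual constraints of $E$ and has objective value at least the cost of $x$. The same is therefore true of $y$. Since $V(y)=\emptyset$, the point $y$ is dual feasible for the whole augmented program. By weak duality, both $x$ and $y$ are optimal. In particular, **one of the sampled programs has optimality gap zero**.

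We use this procedure in two phases.

In phase one, replace $c$ by zero and let $E=\{\pm e_1,\dots,\pm e_m\}$, with unit costs. This program is feasible and bounded. If its value is positive, then $b^\top y>0$ and $y^\top Mv\le0$ for all $v\in\mathcal V$. Thus $y$ certifies that (LP) is infeasible. Otherwise we obtain a feasible solution of (LP), whose support we reduce to at most $m$ columns by Gaussian elimination.

In phase two, take these columns as $E$ and restore the costs. The augmented program is now equivalent to (LP). We obtain an optimal pair or a certificate of unboundedness.

Finally, suppose the data are rational. Points of $Y$ solve linear systems formed from at most $m$ columns, so they have length $(SL)^{O(1)}$. Every other dual point arises from these by applications of Deep, nested to depth $O(\log S/\log\log S)$ over both amplifications. By Lemma 3, this increases lengths by a total factor of

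$$
(m+1)^{O(\log S/\log\log S)}=Q^{O(1)}.
$$

Faces, rounded halfspaces and sampled points have length $Q^{O(1)}$. The subroutines applied to these objects, including (T1) and (T3), have polynomially bounded intermediate lengths. Hence every number has length $(QL)^{O(1)}$. ∎

*Proof of Corollary 2.* By (T2), we may assume that $\Pi$ is nonempty. Let $\hat\Pi$ be the closure of $\{(tz,t):z\in\Pi,\ t>0\}$. Separation for this cone reduces to separation and optimization over $\Pi$ when $t>0$. When $t=0$, it reduces to separation for the recession cone of $\Pi$, which is available by [10, Section 6.4]. Put

$$
P=(\hat\Pi\times\mathbb R_+^m)\cap[-1,1]^{N+1+m}.
$$

This polytope has vertices of polynomial length, and (T2) gives a pricing oracle for it. Its vertices generate the cone $\hat\Pi\times\mathbb R^m_+$. The given problem is to minimize $c^\top z$ over points $(z,t,\zeta)$ of that cone, subject to the $m+1$ equations $Az+\zeta=b$ and $t=1$. Apply Theorem 1. ∎
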